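# Sharp percolation transition for non-monotone transformations of Gaussian fields, with application to two-sided level sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** The upper level sets of the Gaussian free field, and of many other correlated Gaussian fields, are known to have a sharp percolation transition. The existing proofs use the monotone dependence of these sets on the field. They therefore do not cover the two-sided level sets $\{|\varphi|\ge h\}$, for which fast decay of the connectivity was known only for large $h$.

In this paper we prove subcritical sharpness for every Lipschitz function of a vector-valued Gaussian field that can be approximated, in a weak sense, by finite-range moving averages. Neither monotonicity nor positive association is assumed. For the two-sided level sets of the free field on $\mathbb Z^d$, the connectivity decays exponentially at every subcritical level when $d\ge4$, and exponentially up to a logarithmic correction when $d=3$. On every transient vertex-transitive graph, subcritical cluster sizes have finite moments of all orders. Further applications include loop soup occupation fields at half-integer intensities and gamma, beta and $F$ random fields.

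## 1. Introduction

Level sets of random fields are a standard model for spatial structure in physics, imaging and the environmental sciences. As the level increases, the set above it typically passes from a phase with an infinite cluster to a phase without one. The transition is called sharp if, at every level beyond the critical one, large clusters are very unlikely. For independent sites this was proved by Menshikov [11] and by Aizenman and Barsky [1].

Long-range correlations make the problem much harder. For the Gaussian free field $\varphi$ on $\mathbb Z^d$, $d\ge3$, Rodriguez and Sznitman [20] showed that the sets $\{\varphi\ge h\}$ have a finite critical level. Duminil-Copin, Goswami, Rodriguez and Severo [5] proved that the transition is sharp. Severo [21] treated smooth fields with short-range correlations. Muirhead [12] treated a large class of strongly correlated fields with a finite-range decomposition.

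These results concern a scalar Gaussian field, and hence also its increasing transformations. Many fields of interest are not of this type. Examples are the $\chi^2$ and $F$ fields of [23], the beta and Clayton-like fields of [2], and the occupation field of a random walk loop soup at half-integer intensity [10]. All of them are built from sums of squares of independent Gaussian fields.

The basic example is the two-sided level set $\{|\varphi|\ge h\}$. Rodriguez [19] proved that its critical level $\mathfrak h_*$ is finite for $d\ge3$, and that its connectivity function has stretched exponential decay when $h$ is large enough. As he points out, the crossing events are neither increasing nor decreasing in $\varphi$. In particular, a change of level is not a shift of the field, a correspondence on which [5, 12, 21] rely. To our knowledge, it has remained open whether the decay holds for all $h>\mathfrak h_*$. Two-sided sets in dimension two are studied in [7]. The recent sharpness results [8, 14] address short-range dependence and real-valued spin models.

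In this paper we answer this question affirmatively. More generally, we prove sharpness for $\Psi(Z)$, where $Z$ is a vector-valued Gaussian field and $\Psi$ is any Lipschitz function. The key observation concerns the highest level at which the cluster of the origin has at least $n$ vertices. This level is Lipschitz in $Z$ for the supremum norm, so its gradient has bounded $\ell^1$ norm whether or not $\Psi$ is monotone. We bound resampling influences by this gradient, and no Russo formula is needed.

Several ingredients come from earlier work. The decision tree argument is due to O'Donnell, Saks, Schramm and Servedio [15] and was brought to percolation in [6]. Its version with a ghost field is due to Hutchcroft [9]. Resampling all large scales at once is an idea of Muirhead [12], whose paper is the closest to ours. For monotone events, Gaussian influences were bounded in [4]. Threshold levels were used as Lipschitz functionals in the planar papers [13, 18], and we use the rotation argument of Maurey and Pisier [16].

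Section 2 gives a covariance inequality for explorations of a Gaussian field, and Section 3 derives sharpness from it. Section 4 treats the free field, and Section 5 treats gamma and beta fields. Section 6 discusses the limits of the results. The Appendix contains every proof.

## 2. A covariance inequality for Gaussian fields

Throughout, $G$ is an infinite, connected, locally finite, vertex-transitive simple graph with degree $D$, root $o$ and balls $B(o,r)$. We let $Z=\{Z(x),x\in G\}$ be a centered Gaussian field with values in $\mathbb R^k$, whose law is invariant under a transitive group of automorphisms. We write $|\cdot|$ for the Euclidean norm and set $\sigma_0^2=\mathrm E|Z(o)|^2>0$. Positive constants $c,C$ may depend on the model and on the levels considered.

For an integer $v\ge1$, a *$(v,\sigma)$-splitting* of $Z$ is a representation in law

$$
Z(x)=\sum_{i\in I(x)}a_i(x)W_i+F(x)\tag{1}
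$$

with the following properties.

- The $W_i$ are independent standard Gaussian variables, the sets $I(x)$ are finite, and $a_i(x)\in\mathbb R^k$ are deterministic.
- For each $x$, at most $v$ vertices $y$ satisfy $I(x)\cap I(y)\neq\emptyset$.
- $F$ is a centered Gaussian field independent of $(W_i)$, with $\mathrm E|F(x)|^2\le\sigma^2$ for all $x$.

Let $\sigma(v)$ be the infimum of the $\sigma$ for which such a splitting exists. It is nonincreasing and at most $\sigma_0$. Our main assumption is

$$
\sum_{j\ge0}\sigma(2^j)<\infty .\tag{2}
$$

Sometimes we use the stronger assumption

$$
\sigma(v)\le Cv^{-a}\quad\text{for some }a>0.\tag{3}
$$

Neither requires summable or positive correlations.

An *exploration* of a finite set $\Lambda\subset G$ visits distinct vertices of $\Lambda$ one at a time. The choice of the next vertex, and the decision to stop, may depend on an independent random seed and on the values of $Z$ already seen. The next theorem shows that an exploration which rarely visits any given vertex learns little about a smooth function of the field.

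**Theorem 1.** *Suppose that $Z$ has a $(v,\sigma)$-splitting. Consider an exploration of $\Lambda$ that visits each vertex with probability at most $\delta$. Let $\xi\in[0,1]$ be a function of the seed and of the values seen. For every bounded $C^1$ function $g:(\mathbb R^k)^\Lambda\to\mathbb R$ with bounded gradient,*

$$
\operatorname{cov}\{\xi,g(Z)\}\le\frac\pi2\,(\sigma+\sigma_0v\delta)\sum_{x\in\Lambda}\mathrm E|\nabla_xg(Z)|,
$$

*where $\nabla_x$ is the gradient with respect to the value at $x$.*

## 3. Level sets of transformed fields

Let $\Psi:\mathbb R^k\to\mathbb R$ be $L$-Lipschitz, with $L>0$. A vertex $x$ is *open at level $\ell$* if $\Psi\{Z(x)\}\ge\ell$. Let $\mathcal C_\ell$ be the open cluster of $o$, which is empty if $o$ is not open. Define

$$
\theta_n(\ell)=\mathrm P(|\mathcal C_\ell|\ge n),\qquad \theta(\ell)=\mathrm P(|\mathcal C_\ell|=\infty),\qquad \ell_c=\inf\{\ell:\theta(\ell)=0\}.
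$$

Lower level sets are obtained by replacing $\Psi$ with $-\Psi$. We also set

$$
u_n(\ell)=\frac1n\Big\{1+\sum_{j=1}^n\theta_j(\ell)\Big\},\qquad
\omega(u)=15L\inf_{v\ge1}\{\sigma(v)+D\sigma_0vu\},\quad u>0 .
$$

The quantity $u_n(\ell)$ is nonincreasing in both $n$ and $\ell$. It dominates $\theta_n(\ell)$ and tends to $\theta(\ell)$ as $n\to\infty$. The function $\omega$ is positive and nondecreasing.

The following theorem takes the place of the usual differential inequality. It says that raising the level by $\omega(u)$ halves the probability of a large cluster.

**Theorem 2.** *If $u_n(\ell)\le u\le1/4$, then for every integer $j\ge0$,*

$$
\theta_n\{\ell+j\omega(u)\}\le2^{-j}\theta_n(\ell).
$$

Iterating this bound over scales gives our main result.

**Theorem 3.** *Assume (2), and let $\Psi$ be any Lipschitz function. Then:*

*(i) $\ell_c<\infty$.*

*(ii) For every $\ell>\ell_c$ and every $K>0$, we have $\theta_n(\ell)=O(n^{-K})$. In particular, $|\mathcal C_\ell|$ has finite moments of all orders.*

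*(iii) Assume (3) and put $\gamma=a/(1+a)$. For every $\ell>\ell_c$,*

$$
\theta_n(\ell)\le C\exp(-cn^\gamma).
$$

*If moreover $\ell_c>-\infty$, then $\theta(\ell)\ge c(\ell_c-\ell)^{1/\gamma}$ for $\ell_c-1\le\ell<\ell_c$.*

*(iv) If $\sigma(v)=0$ for some $v$, the conclusions of (iii) hold with $\gamma=1$.*

### 3.1. Decay of the connectivity on $\mathbb Z^d$

Let $Z$ be stationary on $\mathbb Z^d$. Let $\pi_n(\ell)$ be the probability that an open path joins the origin to $\{y:|y|_\infty=n\}$.

We say that $Z$ is *approximable with exponent $\kappa>0$* if the following holds for every integer $r\ge1$. There is a centered field $Z_r$, jointly Gaussian with $Z$, whose restrictions to any two sets at $\ell^\infty$ distance greater than $r$ are independent, and

$$
\sup_x\mathrm E|Z(x)-Z_r(x)|^2\le Cr^{-\kappa}.
$$

Once Theorem 3 is available, a renormalization of the kind used in [17] improves the rate.

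**Theorem 4.** *Assume (2), and suppose that $Z$ is approximable with exponent $\kappa$. For every $\ell>\ell_c$ and $n\ge2$,*

$$
\pi_n(\ell)\le
\begin{cases}
C\exp(-cn), & \kappa>1,\\[2pt]
C\exp\{-cn^{\kappa}(\log n)^{-4-2\kappa}\}, & \kappa\le1.
\end{cases}
$$

## 4. Application to the Gaussian free field

Suppose that $G$ is transient, and let $P$ be the transition matrix of the simple random walk. The $k$-component free field $\varphi$ consists of $k$ independent centered Gaussian fields, each with covariance $\sum_{n\ge0}P^n$. The next theorem checks our assumptions for this field, using the random walk decomposition of [5].

**Theorem 5.** *On every transient vertex-transitive graph, $\varphi$ has the law of $\varphi^\circ+2^{-1/2}\zeta$. Here the $\zeta(x)$ are independent standard Gaussian vectors, and $\varphi^\circ$ is an invariant centered Gaussian field independent of $\zeta$. Both $\varphi$ and $\varphi^\circ$ satisfy (2). On $\mathbb Z^d$, $d\ge3$, both satisfy (3) and are approximable with exponent $d-2$.*

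Define

$$
h_+=\inf\{h:\{|\varphi|\ge h\}\text{ does not percolate}\},\qquad
h_-=\sup\{h:\{|\varphi|\le h\}\text{ does not percolate}\}.
$$

Taking $\Psi(z)=\pm|z|$ in Theorems 3 and 4 gives the following.

**Corollary 1.** *Let $k\ge1$. Consider the set $\{|\varphi|\ge h\}$ with $h>h_+$, or the set $\{|\varphi|\le h\}$ with $h<h_-$.*

*(i) On every transient vertex-transitive graph, the size of the cluster of $o$ has finite moments of all orders.*

*(ii) On $\mathbb Z^d$, the probability that the origin is connected to distance $n\ge2$ is at most $Ce^{-cn}$ if $d\ge4$, and at most $C\exp\{-cn/(\log n)^6\}$ if $d=3$.*

For $k=1$ and $G=\mathbb Z^d$, the level $h_+$ is the parameter $\mathfrak h_*$ of [19]. Thus the onset of stretched exponential decay coincides with $\mathfrak h_*$, which settles the question in the Introduction.

By Le Jan's isomorphism [10], $|\varphi|^2/2$ has the law of the occupation field of the continuous-time random walk loop soup of intensity $k/2$. Corollary 1 therefore holds for the upper and lower level sets of that field as well.

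## 5. Application to gamma and beta random fields

We first give a spectral criterion for (3).

**Theorem 6.** *Let a stationary centered Gaussian field on $\mathbb Z^d$ have spectral density $f$ on the torus. Suppose that $f\in L^{1+\eta}$ for some $\eta>0$ and that $1/f$ is Hölder continuous. Then the field satisfies (3). Moreover, it has the law of the sum of a nondegenerate i.i.d. Gaussian field and an independent stationary Gaussian field that satisfies (3).*

The criterion covers every positive Hölder continuous spectral density, for instance that of a Matérn field sampled on the lattice. It also covers the long-memory densities

$$
f(\lambda)=\Big\{\sum_{i=1}^d\sin^2(\lambda_i/2)\Big\}^{-s},\qquad 0<s<d/2 .
$$

The case $s=2$ is the membrane model.

Now let $Z=(Z',Z'')$ consist of $k=\nu+\mu$ independent copies of a scalar field, with $Z'\in\mathbb R^\nu$, $Z''\in\mathbb R^\mu$ and $\nu,\mu\ge1$. The field $|Z|^2/2$ has gamma marginals. The beta random field of [2] is

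$$
Y_{\nu,\mu}(x)=\frac{|Z'(x)|^2}{|Z'(x)|^2+|Z''(x)|^2}=\sin^2\Theta\{Z(x)\},\qquad
\Theta(z',z'')=\arctan\frac{|z'|}{|z''|}.
$$

The Clayton-like field of [2] is $Y_{\nu,2}^{\nu/2}$, and the $F$ field is $(\mu/\nu)\tan^2\Theta(Z)$. Up to a relabeling of the levels, each of these three fields has the same level sets as $\Theta(Z)$.

The function $\Theta$ is discontinuous at the origin, so Theorem 3 does not apply directly. The following theorem shows that an independent Gaussian component removes the singularity.

**Theorem 7.** *Let $s>0$, let $\zeta$ be a standard Gaussian vector in $\mathbb R^{k}$, and let $w$ be a standard Gaussian variable. There is a Lipschitz function $\Psi:\mathbb R^{k}\times\mathbb R\to\mathbb R$ such that, for every $m\in\mathbb R^k$, the variable $\Psi(m,w)$ has the law of $\Theta(m+s\zeta)$.*

**Corollary 2.** *Suppose that the components of $Z$ are independent copies of either the free field on a transient vertex-transitive graph or a field as in Theorem 6. Consider the upper or lower level sets of the associated gamma, beta, Clayton-like or $F$ field. At every level strictly on the non-percolating side of the critical level, the cluster size has finite moments of all orders. On $\mathbb Z^d$, it has a stretched exponential tail.*

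## 6. Concluding remarks

We have shown that subcritical sharpness for Gaussian level sets does not depend on monotonicity in the field. Lipschitz dependence is enough. This gives sharpness for two-sided level sets of the free field and for the standard fields built from sums of Gaussian squares.

The results have several limitations. They say nothing about local uniqueness in the percolating phase, which [5] also establishes for one-sided sets, or about the critical level itself. The exponent $\gamma$ and the logarithmic power in dimension three are not expected to be optimal. We have treated discrete index sets only. Finally, loop soups whose intensity is not a half-integer do not have the Gaussian representation used here, and our method does not cover them.

## Appendix

### Proof of Theorem 1

Put $m_x=\mathrm E|\nabla_xg(Z)|$. Let $Y,Y',Y''$ be independent centered Gaussian vectors in $(\mathbb R^k)^\Lambda$. Suppose that $Y'$ and $Y''$ have the same law and that $Y+Y'$ has the law of $Z$ on $\Lambda$. We first show that

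$$
\mathrm E|g(Y+Y')-g(Y+Y'')|\le\frac\pi2\sum_{x\in\Lambda}m_x\{\mathrm E|Y'(x)|^2\}^{1/2}.\tag{4}
$$

For $\alpha\in[0,\pi/2]$, the vector $Y'\cos\alpha+Y''\sin\alpha$ and its derivative in $\alpha$ are independent copies of $Y'$. Hence

$$
\mathrm E\Big|\frac{d}{d\alpha}\,g(Y+Y'\cos\alpha+Y''\sin\alpha)\Big|\le\sum_xm_x\,\mathrm E|Y'(x)|.
$$

Integrating over $\alpha$ gives (4).

Now realize $Z$ as in (1), and let $(\tilde F,\tilde W)$ be an independent copy of $(F,W)$. Let $y_1,\dots,y_\tau$ be the visited vertices, and put $M=|\Lambda|$. Set

$$
J_t=I(y_t)\setminus\bigcup_{s<t}I(y_s)\quad(t\le\tau),\qquad J_t=\emptyset\quad(\tau<t\le M).
$$

Let $\mathcal F_t$ be generated by the seed, by $F$, by the vertices visited up to step $t$, and by the $W_i$ with $i\in J_1\cup\dots\cup J_t$. Then $J_{t+1}$ is $\mathcal F_t$-measurable and $\xi$ is $\mathcal F_M$-measurable. By induction on $t$, the remaining $W_i$ are independent standard Gaussian variables given $\mathcal F_t$.

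For $0\le t\le M$, define $Z^{(t)}$ by (1), with $F$ replaced by $\tilde F$ and with $W_i$ replaced by $\tilde W_i$ for $i\in J_1\cup\dots\cup J_t$. Given $\mathcal F_t$, the field $Z^{(t)}$ has the law of $Z$. In particular $Z^{(M)}$ is independent of $\xi$. Since $0\le\xi\le1$,

$$
\operatorname{cov}\{\xi,g(Z)\}=\mathrm E\big[\xi\{g(Z)-g(Z^{(M)})\}\big]
\le\mathrm E|g(Z)-g(Z^{(0)})|+\sum_{t=0}^{M-1}\mathrm E|g(Z^{(t)})-g(Z^{(t+1)})|.
$$

By (4) with $Y'=F$ and $Y''=\tilde F$, the first term is at most $(\pi/2)\sigma\sum_xm_x$.

For the $t$-th term of the sum, apply (4) conditionally on $\mathcal F_t$, with

$$
Y'(x)=\sum_{i\in J_{t+1}\cap I(x)}a_i(x)W_i
$$

and with $Y''$ the same sum in $\tilde W$. Since $\sum_i|a_i(x)|^2\le\sigma_0^2$, we have

$$
\big[\mathrm E\{|Y'(x)|^2\mid\mathcal F_t\}\big]^{1/2}\le\sigma_0\,\mathbb 1\{t<\tau,\ I(y_{t+1})\cap I(x)\ne\emptyset\}.
$$

The sum of these indicators over $t$ counts the visited vertices $y$ with $I(y)\cap I(x)\neq\emptyset$. Its expectation is at most $v\delta$. The sum over $t$ is therefore at most $(\pi/2)\sigma_0v\delta\sum_xm_x$. ∎

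### Proof of Theorem 2

Fix $\varepsilon>0$ and let $\Lambda=B(o,n)$. For $z\in(\mathbb R^k)^\Lambda$, define

$$
T(z)=\max_S\min_{x\in S}\Psi\{z(x)\},
$$

where $S$ ranges over the connected sets of $n$ vertices that contain $o$. All these sets lie in $\Lambda$, and $\theta_n(\ell')=\mathrm P\{T(Z)\ge\ell'\}$ for every $\ell'$.

The function $T$ is $L$-Lipschitz for the norm $\max_x|z(x)|$. Convolving it with a smooth probability density of small support gives a smooth function $\bar T$ with $\sup|\bar T-T|<\varepsilon/4$ and the same Lipschitz bound. By duality of norms,

$$
\sum_{x\in\Lambda}|\nabla_x\bar T|\le L .
$$

Choose a smooth $\chi$ that equals $0$ on $(-\infty,\ell+\varepsilon/4]$, equals $1$ on $[\ell+3\varepsilon/4,\infty)$, and satisfies $0\le\chi'\le3/\varepsilon$. Put $g=\chi(\bar T)$. Then

$$
\mathbb 1\{T\ge\ell+\varepsilon\}\le g\le\mathbb 1\{T\ge\ell\},
$$

and $\nabla g$ vanishes unless $\ell<T<\ell+\varepsilon$. Consequently,

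$$
\sum_{x\in\Lambda}\mathrm E|\nabla_xg(Z)|\le\frac{3L}{\varepsilon}\{\theta_n(\ell)-\theta_n(\ell+\varepsilon)\}.\tag{5}
$$

Next we define an exploration, in which "open" refers to level $\ell$. Mark each vertex of $\Lambda$ independently with probability $1/n$, and use the marks as the seed. Visit all marked vertices. Then, as long as possible, visit a new vertex of $\Lambda$ adjacent to a visited open vertex. The visited open vertices are exactly those whose open cluster in $\Lambda$ contains a mark. Let $\xi$ be the indicator that $o$ is one of them.

By invariance and a union bound, the open cluster in $\Lambda$ of any given vertex contains a mark with probability at most

$$
\mathrm E\min(1,|\mathcal C_\ell|/n)=\frac1n\sum_{j=1}^n\theta_j(\ell).
$$

A visited vertex is marked or has a neighbor whose open cluster contains a mark. Each vertex is thus visited with probability at most $Du_n(\ell)\le Du$. Also $\mathrm E\xi\le u\le1/4$.

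If $g(Z)>0$, the open cluster of $o$ in $\Lambda$ has at least $n$ vertices, and so $\mathrm E(\xi\mid Z)\ge1-e^{-1}$. Hence

$$
\operatorname{cov}\{\xi,g(Z)\}\ge\Big(1-\frac1e-\frac14\Big)\mathrm Eg(Z)\ge\frac13\,\theta_n(\ell+\varepsilon).\tag{6}
$$

Combine (5), (6) and Theorem 1, and take the infimum over all splittings. Since $9\pi/2<15$, we obtain

$$
\theta_n(\ell+\varepsilon)\le\frac{\omega(u)}{\varepsilon}\{\theta_n(\ell)-\theta_n(\ell+\varepsilon)\}.
$$

With $\varepsilon=\omega(u)$, this is the claim for $j=1$. The hypothesis $u_n\le u$ persists at higher levels, so the general case follows by induction. ∎

### Proof of Theorem 3

Taking $v=2^j$ in the definition of $\omega$ gives

$$
\omega(4^{-j})\le15L\{\sigma(2^j)+D\sigma_02^{-j}\}.
$$

By (2) and monotonicity, $\sum_j\omega(2^{-j})<\infty$. A nonincreasing summable sequence is $o(1/j)$. Therefore, as $u\downarrow0$,

$$
\Omega(u):=2\sum_{j\ge0}\omega(2^{-j}u)\to0,\qquad \omega(u)\log(1/u)\to0.\tag{7}
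$$

Suppose that $u_M(\ell)\le u\le1/4$. For every $n\ge M$, Theorem 2 gives $\theta_n\{\ell+2\omega(u)\}\le u/4$. Splitting the sum that defines $u_{4M}$ at the index $M$, we obtain

$$
u_{4M}\{\ell+2\omega(u)\}\le\frac{Mu+3Mu/4}{4M}\le\frac u2 .
$$

By induction, $u_{4^jM}\{\ell+\Omega(u)\}\le2^{-j}u$ for all $j$. If $\theta(\ell)<u$, a suitable $M$ exists because $u_n(\ell)\to\theta(\ell)$. We have proved that

$$
\theta(\ell)<u\le\tfrac14\quad\Longrightarrow\quad u_n\{\ell+\Omega(u)\}=O(n^{-1/2}),\ \text{ and hence }\ \ell_c\le\ell+\Omega(u).\tag{8}
$$

For large $\ell$, we have $\theta(\ell)\le\mathrm P[\Psi\{Z(o)\}\ge\ell]<1/4$. So (8) proves (i).

For (ii), write $\ell=\ell_0+3\varepsilon$ with $\ell_0>\ell_c$ and $\varepsilon>0$. Choose $u\le1/4$ with $\Omega(u)\le\varepsilon$. Since $\theta(\ell_0)=0$, (8) gives $u_n(\ell_0+\varepsilon)\le Cn^{-1/2}$. For large $n$, Theorem 2 yields

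$$
\theta_n(\ell_0+2\varepsilon)\le2^{-\lfloor\varepsilon/\omega(Cn^{-1/2})\rfloor}.
$$

By (7), this decays faster than every power of $n$, which proves (ii). It also shows that $u_n(\ell_0+2\varepsilon)\le C/n$. A second application of Theorem 2 gives, for large $n$,

$$
\theta_n(\ell)\le2^{-\lfloor\varepsilon/\omega(C/n)\rfloor}.\tag{9}
$$

Under (3), the choice $v=\lceil u^{-1/(1+a)}\rceil$ gives $\omega(u)\le Cu^\gamma$ for $u\le1$, and hence $\Omega(u)\le Cu^\gamma$. The tail bound in (iii) now follows from (9). If $\theta(\ell)<1/4$, letting $u\downarrow\theta(\ell)$ in (8) gives $\ell_c-\ell\le C\theta(\ell)^\gamma$. If $\theta(\ell)\ge1/4$, the lower bound in (iii) is immediate.

In case (iv) we have $\omega(u)\le Cu$, and the same argument applies. ∎

### Proof of Theorem 4

Let $M,r\ge1$ be integers, let $M'=2M+r+1$, and let $\varepsilon>0$. Consider an open path from the origin to a point $y$ with $|y|_\infty=M'$. It contains a path from the center to the boundary of each of the boxes $[-M,M]^d$ and $y+[-M,M]^d$. These boxes are at distance $r+1$.

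By a union bound and the Gaussian tail bound, the probability that $L|Z-Z_r|>\varepsilon$ somewhere in one such box is at most

$$
\beta=CM^d\exp(-c\varepsilon^2r^\kappa).
$$

If this happens in neither box, paths open at level $\ell'+2\varepsilon$ for $Z$ are open at level $\ell'+\varepsilon$ for $Z_r$. The two resulting events for $Z_r$ are independent. Comparing back with $Z$, each has probability at most $\pi_M(\ell')+\beta$. Summing over $y$ gives

$$
\pi_{M'}(\ell'+2\varepsilon)\le(3M')^d\{\pi_M(\ell')^2+5\beta\}.\tag{10}
$$

Here we used $(\pi_M+\beta)^2+2\beta\le\pi_M^2+5\beta$ for $\beta\le1$. The bound is trivial for $\beta>1$.

Given $\ell>\ell_c$, choose $\ell_0>\ell_c$ and $\varepsilon>0$ with $\ell_0+4\varepsilon\le\ell$. For a large integer $M_0$, set

$$
r_j=\Big\lceil\frac{M_j}{(j+1)^2}\Big\rceil,\qquad M_{j+1}=2M_j+r_j+1,\qquad \ell_{j+1}=\ell_j+\frac{2\varepsilon}{(j+1)^2}.
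$$

Then $\ell_j\le\ell$ and $M_{j+1}\le4M_j$. Also $2^jM_0\le M_j\le C2^jM_0$, with $C$ independent of $M_0$. Put $q_j=M_j^{2d}\pi_{M_j}(\ell_j)$. For $M_0$ large, (10) gives

$$
q_{j+1}\le\tfrac12q_j^2+CM_j^{4d}\exp\{-cM_j^\kappa(j+1)^{-4-2\kappa}\},\tag{11}
$$

with constants independent of $M_0$ and $j$.

Let $b_j=2^j$ if $\kappa>1$, and $b_j=2^{\kappa j}(j+1)^{-4-2\kappa}$ if $\kappa\le1$. In both cases $b_0=1$ and $b_{j+1}\le2b_j$. For $M_0$ large, the last term of (11) is at most $\tfrac12e^{-b_{j+1}}$ for all $j$.

Since $\pi_n\le\theta_n$, Theorem 3(ii) also gives $q_0\le e^{-1}$ for $M_0$ large. By induction, $q_j\le e^{-b_j}$ for all $j$. The theorem follows because $\pi_n(\ell)$ is nonincreasing in $n$ and $\ell$. ∎

### Proof of Theorem 5

Independent components can be split separately, so we may take $k=1$. Let $Q=(I+P)/2$. Then $\sum_nP^n=\frac12\sum_nQ^n$.

For a vertex $x$ and an edge $e$, put $A(x,e)=(2D)^{-1/2}\mathbb 1\{x\in e\}$. Then $Q=AA^\top$. Hence $Q^n=K_nK_n^\top$, where $K_{2j}=Q^j$ and $K_{2j+1}=Q^jA$.

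Take independent families $W^{(n)}$ of independent standard Gaussian variables, indexed by vertices for even $n$ and by edges for odd $n$. In law,

$$
\varphi=2^{-1/2}\sum_{n\ge0}K_nW^{(n)}.\tag{12}
$$

The term $n=0$ is $2^{-1/2}\zeta$, and we let $\varphi^\circ$ be the sum of the other terms. The rest of the proof applies to both $\varphi$ and $\varphi^\circ$.

The $n$-th terms at $x$ and $y$ share a Gaussian variable only if $x$ and $y$ are at distance at most $n$. Separating the terms with $n\le r$ from the others therefore gives a splitting with

$$
v=|B(o,r)|,\qquad \sigma^2=\frac12\sum_{n>r}Q^n(o,o).
$$

We use two classical facts on vertex-transitive graphs; see [22, Sections 5 and 14].

- If $G$ is transient, then either $|B(o,r)|\asymp r^d$ for an integer $d\ge3$, or $|B(o,r)|\ge c_sr^s$ for every $s$.
- If $|B(o,r)|\ge cr^s$ for all $r$, then $Q^n(o,o)\le Cn^{-s/2}$.

In the polynomial case, $\sigma^2\le Cr^{1-d/2}$, so (3) holds with $a=(d-2)/(4d)$. In the other case, $s=10$ gives $\sigma\le Cr^{-2}$. Since $v\le D^{r+1}$, we get $\sigma(2^j)=O(j^{-2})$, which proves (2).

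On $\mathbb Z^d$, define the approximation at $x$ by deleting from (12) all variables whose vertex or edge is not contained in $x+[-r/2,r/2]^d$. Sets at distance greater than $r$ then use disjoint families of variables.

The entries of $K_n$ are nonnegative and at most $C(n+1)^{-d/2}$. By Hoeffding's inequality for the lazy walk, the deleted entries in a row of $K_n$ sum to at most $C\exp\{-cr^2/(n+1)\}$. The variance of the error is thus at most

$$
C\sum_{n\ge0}(n+1)^{-d/2}\exp\{-cr^2/(n+1)\}\le Cr^{2-d}.\qquad∎
$$

### Proof of Theorem 6

We may assume that $\eta\le1$ and that $p=1/f$ is Hölder continuous with an exponent $\beta\in(0,1)$. Integrals over the torus are taken with respect to normalized Lebesgue measure.

For $0<t\le1/2$, put $h=(p+t)^{-1/2}$. This function is even, is bounded below uniformly in $t$, and has Hölder constant at most $Ct^{-3/2}$. Its Fejér mean $h_r$, of degree $r$ in each variable, satisfies

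$$
\sup|h_r-h|\le Ct^{-3/2}r^{-\beta}.
$$

We can therefore choose $r\le Ct^{-5/(2\beta)}$ such that $|h_r-h|\le th$.

The real, even trigonometric polynomial $q=(1-t)h_r$ satisfies $(1-t)^2h\le q\le h$. Since $h^2\le f$,

$$
0\le f-q^2\le\frac{tf^2}{1+tf}+4tf\le t^\eta f^{1+\eta}+4tf .
$$

Take the moving average whose weights are the Fourier coefficients of $q$, and add an independent stationary Gaussian field with spectral density $f-q^2$. This is a splitting with $v=(4r+1)^d$ and $\sigma^2\le Ct^\eta$. Hence (3) holds.

Finally, let $s^2=1/(2\sup p)$, so that $f\ge2s^2$. The density $f-s^2$ belongs to $L^{1+\eta}$, and its reciprocal $p/(1-s^2p)$ is Hölder continuous. The first part applies to it. The constant density $s^2$ gives the i.i.d. component. ∎

### Proof of Theorem 7

Let $\phi_m$ be the density of $m+s\zeta$, and let $\Phi$ be the standard Gaussian distribution function. For $0<t<\pi/2$, put

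$$
H(t,m)=\mathrm P\{\Theta(m+s\zeta)\le t\},\qquad
S(t,m)=\int_{\Theta=t}\phi_m\,dA,
$$

where $dA$ is surface measure on the cone $\{\Theta=t\}$.

Use the coordinates $z=\rho(e'\sin t,e''\cos t)$, with $\rho>0$ and unit vectors $e'\in\mathbb R^\nu$, $e''\in\mathbb R^\mu$. They show that $H$ is smooth and that it increases strictly from $0$ to $1$ as a function of $t$. Since $|\nabla\Theta(z)|=1/|z|$, they also give

$$
\partial_tH=\int_{\Theta=t}|z|\,\phi_m(z)\,dA(z).
$$

The cone is invariant under $z\mapsto-z$. Under the probability measure $\phi_m\,dA/S$, the radius $\rho=|z|$ therefore has density proportional to

$$
e^{-\rho^2/(2s^2)}\,\rho^{k-2}\iint\cosh\big\{\rho\,\langle m,(e'\sin t,e''\cos t)\rangle/s^2\big\}\,de'\,de''.
$$

As $k\ge2$, this is the density of $s|w|$ multiplied by a nondecreasing function of $\rho$. The mean radius is thus at least $s\sqrt{2/\pi}$. Hence

$$
\partial_tH\ge s\sqrt{2/\pi}\;S.\tag{13}
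$$

The divergence theorem gives $|\nabla_mH|\le S$. The Gaussian isoperimetric inequality [3] states that a set of standard Gaussian measure $p$ has Gaussian perimeter at least $\Phi'\{\Phi^{-1}(p)\}$. After scaling by $s$, it gives

$$
\Phi'\{\Phi^{-1}(H)\}\le sS.
$$

Define $\Psi$ by $H\{\Psi(m,w),m\}=\Phi(w)$. This is the quantile transformation, so $\Psi(m,w)$ has the required law. Implicit differentiation and (13) yield

$$
|\nabla_m\Psi|=\frac{|\nabla_mH|}{\partial_tH}\le\frac1s\sqrt{\frac\pi2},\qquad
0\le\partial_w\Psi=\frac{\Phi'(w)}{\partial_tH}\le\sqrt{\frac\pi2}.
$$

Thus $\Psi$ is Lipschitz. ∎

### Proofs of Corollaries 1 and 2

Corollary 1 follows from Theorems 3, 4 and 5, with $\Psi(z)=\pm|z|$ and $\kappa=d-2$. The statements on gamma fields in Corollary 2 follow in the same way from Theorems 3, 5 and 6.

For the other fields, Theorems 5 and 6 give $Z=Z^\circ+s\zeta$ in law. Here $s>0$, the vectors $\zeta(x)$ are independent standard Gaussian and independent of $Z^\circ$, and $Z^\circ$ satisfies (2). On $\mathbb Z^d$, it satisfies (3).

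Given $Z^\circ$, the variables $\Theta\{Z(x)\}$ are independent. By Theorem 7, the whole field $\Theta(Z)$ therefore has the law of $\Psi(Z^\circ,w)$, where the $w(x)$ are independent standard Gaussian variables, independent of $Z^\circ$.

Appending $w$ to a $(v,\sigma)$-splitting of $Z^\circ$ gives a $(v,\sigma)$-splitting of $(Z^\circ,w)$. Theorem 3, applied to this field with $\pm\Psi$, completes the proof. ∎
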